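\documentclass[11pt,reqno]{amsart}
\usepackage[textheight=610pt,textwidth=410pt]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\hs}{\mathfrak{h}}
\newcommand{\ks}{\mathfrak{k}}
\newcommand{\ls}{\mathfrak{l}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}

\title[A product theorem for cube complexes]{A Helfgott-type product theorem for groups acting on CAT(0) cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

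\begin{abstract}
We relate the size of a finite symmetric set of automorphisms of a $d$-dimensional CAT(0) cube complex to its growth rate $K$. Such a set is covered by polynomially many (in $K$) cosets of a subgroup preserving a flat, and the polynomial depends only on $d$. For actions with stabilizers of bounded order, this determines which subgroups have uniform product set growth, and it gives polynomial bounds in the structure theorem for sets of small tripling. The proof rests on a Basmajian-type inequality for half-spaces.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a nonempty finite subset of a group $G$, and let $S^n$ be the set of products of $n$ elements of $S$. We call $S$ \emph{symmetric} if $S=S^{-1}$. The \emph{entropy} of $S$ is
\[
h(S):=\lim_{n\to\infty}\frac1n\log|S^n|=\inf_{n\geq1}\frac1n\log|S^n|.
\]
It is at most $\log|S|$. The problem of product set growth is to find the algebraic reason whenever it is much smaller. A set with $|S^3|\leq K|S|$ has entropy $O(\log 2K)$, so this contains the problem of describing sets of small tripling.

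Breuillard, Green and Tao \cite{BGT12} proved that in any group, a set with $|S^3|\leq K|S|$ is covered by a bounded number of cosets of a finite-by-nilpotent subgroup. Their proof gives no explicit bound in terms of $K$. Polynomial bounds are known for many linear groups, following Helfgott's product theorem \cite{Hel08,BGT11,PS16}. Bounds on all the powers $S^n$ have come mostly from negative curvature. After the work of Razborov \cite{Raz14} and Safin \cite{Saf11} on free groups, they were obtained by Button \cite{But13} for free products and limit groups, and by Delzant and Steenbock \cite{DS20} for hyperbolic groups and acylindrical actions on trees. Cerocchi and Sambusetti \cite{CS21} compared entropy with cardinality in groups with acylindrical splittings. Wan and Yang \cite{WY23} treated products of hyperbolic spaces, assuming a weak form of acylindricity on each factor. The result closest to ours is due to Kerr, who derived it from her theorem on mapping class groups.

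\begin{theorem*}[\cite{Ker21}]
Let $G$ be a finitely generated group that virtually embeds in a right-angled Artin group. There are $\alpha,\beta>0$, depending on $G$, such that
\[
|S^n|\geq(\alpha|S|)^{\beta n}\qquad\text{for all }n\geq1
\]
whenever $S\subset G$ is finite and symmetric and no finite-index subgroup of $\langle S\rangle$ has infinite center.
\end{theorem*}

An estimate of this form is called \emph{uniform product set growth}. The groups in Kerr's theorem act properly on finite-dimensional CAT(0) cube complexes, and the question we settle is whether such an action is enough. The methods above use linearity or acylindricity, and a cubulated group may offer neither. The simple groups of Burger and Mozes \cite{BM00}, which are lattices in products of two trees, are examples. To our knowledge the question was open already for them. For square complexes, Kar and Sageev \cite{KS19} and Gupta, Jankiewicz and Ng \cite{GJN23} bound $h(S)$ from below by a positive constant unless $\langle S\rangle$ preserves a flat, but these bounds do not increase with $|S|$.

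The center is a real obstruction. Suppose that a finite-index subgroup of $\langle S\rangle$, which we may take to be normal, has infinite center. Adding to $S$ a finite conjugation-invariant subset of this center makes $|S|$ as large as we like and does not change $h(S)$. Call a subgroup $B$ of a group $\Gamma$ \emph{virtually central} if a finite-index subgroup of $B$ lies in the center of a finite-index subgroup of $\Gamma$. Our main result says that such subgroups are the only obstruction.

\begin{theorem}\label{th:main}
For all $d,q\geq1$ there is a constant $C=C(d,q)$ with the following property. Let $G$ act on a CAT(0) cube complex of dimension at most $d$, with vertex stabilizers of order at most $q$. Then every finite symmetric set $S\subset G$ is covered by at most
\[
C\,e^{312\,d^5\,h(S)}
\]
left cosets of a virtually central abelian subgroup of $\langle S\rangle$.
\end{theorem}

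The hypothesis on the action is that of the Tits alternative of Sageev and Wise \cite{SW05}. It holds for every proper cocompact action, but neither cocompactness nor local finiteness is required.

\begin{corollary}\label{cor:main}
Let $G$ and $C$ be as in Theorem \ref{th:main}. Set $\alpha=(2^dqC)^{-1}$ and $\beta=(312d^5)^{-1}$.
\begin{enumerate}
\item If $S\subset G$ is finite and symmetric and no finite-index subgroup of $\langle S\rangle$ has infinite center, then $|S^n|\geq(\alpha|S|)^{\beta n}$ for all $n\geq1$.
\item If $A\subset G$ is any nonempty finite set with $|A^3|\leq K|A|$, then $A$ is covered by at most $C(3K)^{3/\beta}$ left cosets of a virtually central abelian subgroup of $\langle A\rangle$.
\item Suppose that no finite-index subgroup of $G$ has infinite center, and that $G$ is the fundamental group of a closed Riemannian manifold whose volume entropy times diameter is at most $E$. Then $G$ belongs to a finite list of isomorphism types depending only on $d$, $q$ and $E$.
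\end{enumerate}
\end{corollary}

Theorem \ref{th:main} will follow from a statement with no hypothesis on the action. A \emph{flat} is a convex subspace isometric to some $\R^r$, where $r=0$ is allowed.

\begin{theorem}\label{th:general}
Let $G$ act on a CAT(0) cube complex $X$ of dimension at most $d$, where $d\geq1$. Every finite symmetric set $S\subset G$ is covered by at most
\[
(2d^5)^d\,e^{52\,d^3\,h(S)}
\]
left cosets of a subgroup $H\leq\langle S\rangle$ that acts by translations on a flat of $X$. Moreover, there is a homomorphism $H\to\Z^d$ whose kernel fixes a point of $X$.
\end{theorem}

Our starting point is an idea of Balacheff and Fisac \cite{BF23}. To get a Riemannian version of Basmajian's identity \cite{Bas93}, they concatenate orthogeodesics, passing to the other side of the doubled surface after each one. The resulting ping-pong map is not a homomorphism. It is injective nonetheless, because a word can be read from the nested half-planes that it enters. The entropy therefore bounds a weighted count of all the orthogeodesics at once. In Section \ref{sec:basmajian} we carry this argument over to cube complexes, where each letter of a word can be read up to $d$ choices. We write $|g|$ for the word length with respect to $S$.

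\begin{theorem}\label{th:basmajian}
Let $G$, $X$ and $S$ be as in Theorem \ref{th:general}, and let $\hs$ be a half-space of $X$. Let $(g_i)_{i\in I}$ be elements of $\langle S\rangle$ such that $g_i\hs\subset\hs$ for all $i$, and $g_i\hs\not\subset g_j\hs$ for $i\neq j$. Then
\[
\sum_{i\in I}e^{-h(S)|g_i|}\leq d.
\]
\end{theorem}

Section \ref{sec:product} turns this inequality into the other results. We find a half-space, or a periodic family of half-spaces, that has few translates under $S$. We then pass to its stabilizer, and show that this can be repeated at most $d$ times. The section ends with examples on the optimality of the statements.

\section{A Basmajian-type inequality for half-spaces}\label{sec:basmajian}

We first fix notation and prove Theorem \ref{th:basmajian}. We then use it twice, to bound antichains and chains among the translates of a well-chosen half-space.

\subsection{Notation and proof of Theorem \ref{th:basmajian}}

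Throughout, $X$ is a CAT(0) cube complex of dimension at most $d$, with a base vertex $p$, and groups act by cubical automorphisms. We refer to \cite{Sag95,BH99} for background. Adding the identity to $S$ does not change $h(S)$, so we assume that $S$ is symmetric and contains $1$. We set $\Gamma=\langle S\rangle$ and $h=h(S)$.

Each hyperplane divides the vertices of $X$ into two nonempty \emph{half-spaces} $\hs$ and $\hs^*$. Two half-spaces $\hs,\ks$ are \emph{nested} if one contains the other, equality being allowed. They \emph{cross} if each of $\hs,\hs^*$ meets each of $\ks,\ks^*$. We use two standard facts.
\begin{itemize}
\item[(F1)] The number of half-spaces that contain a vertex $y$ but not a vertex $x$ is the distance $\dist(x,y)$ in the $1$-skeleton. In particular, an infinite strictly decreasing sequence of half-spaces has empty intersection.
\item[(F2)] A family of pairwise crossing half-spaces has at most $d$ members.
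\end{itemize}
If $\hs\cap\ks$ and $\hs^*\cap\ks^*$ are both nonempty, then $\hs$ and $\ks$ are nested or cross.

A set of half-spaces is a \emph{chain} if any two members are nested, and an \emph{antichain} if no two distinct members are nested. The \emph{width} of a set of half-spaces is the largest size of an antichain in it. By Dilworth's theorem, a finite set of width $w$ is a union of $w$ chains. We write $S\hs=\{s\hs\mid s\in S\}$, and $\Lambda^*=\{\hs^*\mid\hs\in\Lambda\}$ for a set $\Lambda$ of half-spaces.

\begin{proof}[Proof of Theorem \ref{th:basmajian}]
A vertex lies in at most $d$ of the half-spaces $g_i\hs$. Indeed, those that contain it all miss $\hs^*$ and no two are nested, so they cross pairwise.

Consider the ping-pong map
\[
\varphi_n:I^n\to\Gamma,\qquad(i_1,\ldots,i_n)\mapsto g_{i_1}\cdots g_{i_n}.
\]
We claim that a vertex $x$ lies in $\varphi_n(w)\hs$ for at most $d^n$ words $w=(i_1,\ldots,i_n)$. Since $\varphi_n(w)\hs\subset g_{i_1}\hs$, there are at most $d$ choices for $i_1$. The claim follows by induction, applied to the vertex $g_{i_1}^{-1}x$. Hence every fiber of $\varphi_n$ has at most $d^n$ elements.

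For $t>h$ the series $\sum_{g\in\Gamma}e^{-t|g|}$ converges, and
\[
\Big(\sum_{i\in I}e^{-t|g_i|}\Big)^n\leq\sum_{w\in I^n}e^{-t|\varphi_n(w)|}\leq d^n\sum_{g\in\Gamma}e^{-t|g|}.
\]
Take $n$-th roots, let $n\to\infty$, and then let $t$ decrease to $h$.
\end{proof}

We will use the theorem in the following form. For every half-space $\hs$ and every $r\geq1$,
\begin{equation}\label{eq:width}
\{g\hs\mid g\in S^r,\ g\hs\subset\hs\}\quad\text{has width at most}\quad d\,e^{rh}.
\end{equation}

\begin{remark}
If the family in Theorem \ref{th:basmajian} has the form $(a^nc_j)$, with $n\geq0$ and $j\in J$, then summing over $n$ gives
\[
h\,|a|\geq\frac1d\sum_{j\in J}e^{-h|c_j|}.
\]
This has the shape of the inequality in \cite{BF23}, with $|a|$ as the boundary length and the numbers $|c_j|$ as the orthospectrum.
\end{remark}

\subsection{On antichains and chains of translates}

For an automorphism $a$ of $X$, let
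\[
U(a)=\{\hs\mid a^m\hs\subsetneq\hs\text{ for some }m\geq1\}
\]
be the set of half-spaces \emph{skewered} by $a$, in the terminology of \cite{CS11}. We have $U(gag^{-1})=gU(a)$ and $U(a^{-1})=U(a)^*$, and $U(a^m)=U(a)$ for $m\geq1$. The next lemma is well known.

\begin{lemma}\label{lem:skewer}
For any vertex $x$, the following are equivalent:
\begin{enumerate}
\item $\hs\in U(a)$;
\item $a^nx\in\hs$ and $a^{-n}x\notin\hs$ for all large $n$;
\item $a^k\hs\subsetneq\hs$ for some $1\leq k\leq d$.
\end{enumerate}
Any two members of $U(a)$ intersect, and they are nested or cross. The set $U(a)$ has width at most $d$ and is a finite union of $\langle a\rangle$-orbits.
\end{lemma}

\begin{proof}
Suppose that $a^m\hs\subsetneq\hs$. By (F1), the decreasing sequences $(a^{mn}\hs)_{n\geq0}$ and $(a^{-mn}\hs^*)_{n\geq0}$ have empty intersection. Applying this to the vertices $x,ax,\ldots,a^{m-1}x$ gives (2).

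Assume (2). For large $n$, the half-spaces $\hs,a\hs,\ldots,a^d\hs$ all contain $a^nx$ and miss $a^{-n}x$. By (F2) two of them are nested, so $\hs$ and $a^k\hs$ are nested for some $1\leq k\leq d$. If $\hs\subset a^k\hs$, then $a^{n-kj}x\in\hs$ for all $j\geq0$, contradicting (2). This proves (3), which implies (1).

By (2), two members of $U(a)$ intersect and so do their complements. The bound on the width then follows from (F2). Also by (2), each $\langle a\rangle$-orbit in $U(a)$ has a member containing $ax$ but not $x$. So there are finitely many orbits by (F1).
\end{proof}

The bound \eqref{eq:width} concerns only the translates of $\hs$ that lie inside $\hs$. To control the others we need an element that sends one side of the hyperplane into the other, a \emph{flip} in the language of \cite{CS11}. It plays the part of the reflection of the doubled surface in \cite{BF23}.

\begin{lemma}\label{lem:antichain}
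Let $\ks\in U(g)$ for some $g\in\Gamma$. There is $\hs\in\Gamma\ks$ such that $S\hs$ has width at most $2d^2e^{6h}$.
\end{lemma}

\begin{proof}
Call a half-space $\hs$ \emph{large} if the members of $S\hs$ intersect pairwise. This holds if $\hs$ contains the finite set $Sp$. By Lemma \ref{lem:skewer} we can therefore fix $n$ such that $g^{-n}\ks$ and $g^n\ks^*$ are large.

Suppose first that every member of $\Gamma\ks$ is large, and take $\hs=g^n\ks$. Both $\hs$ and $\hs^*$ are large, so any two members of $S\hs$ are nested or cross. Then $S\hs$ has width at most $d$.

Otherwise, since $S$ generates $\Gamma$, there are a large $\hs\in\Gamma\ks$ and an $s\in S$ such that $s\hs$ is not large. Choose $s_1,s_2\in S$ with $s_1s\hs\cap s_2s\hs=\emptyset$. Then $\rho=(s_1s)^{-1}s_2s\in S^4$ satisfies $\rho\hs\subset\hs^*$.

Let $g_1\hs,\ldots,g_m\hs$ be an antichain of size $m$, with $g_i\in S$. As $\hs$ is large, any two of its members cross or have disjoint complements. Choose a maximal pairwise crossing subfamily. It has at most $d$ members, and every other member fails to cross one of them. So there is an index $j$ such that $g_i\hs^*\subset g_j\hs$ for at least $(m-d)/d$ indices $i$. For these indices,
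\[
\rho g_j^{-1}g_i\,\hs^*\subset\rho\hs\subset\hs^*,
\]
and the half-spaces on the left form an antichain. By \eqref{eq:width}, applied to $\hs^*$ with $r=6$, we get $(m-d)/d\leq de^{6h}$. Thus $m\leq2d^2e^{6h}$.
\end{proof}

Entropy alone cannot bound the chains in $S\hs$, as $\Z$ acting on a line shows. It does so once there is some branching. Say that $\hs$ is \emph{$r$-branching} if there are $x,y\in S^r$ such that $x\hs$ and $y\hs$ are disjoint and contained in $\hs$.

\begin{lemma}\label{lem:chain}
If $\hs$ is $r$-branching, then every chain in $S\hs$ has at most $d^2e^{(2r+4)h}$ members.
\end{lemma}

\begin{proof}
Let $x,y$ be as in the definition, and let $g_1\hs\supsetneq\cdots\supsetneq g_m\hs$ with $g_i\in S$. All the half-spaces $g_1^{-1}g_ix\hs$ lie in $\hs$. By \eqref{eq:width} and Dilworth's theorem, they are covered by at most $w=de^{(r+2)h}$ chains. The same holds with $y$ in place of $x$.

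Suppose that $m>w^2$. Then there are $i<j$ such that $g_ix\hs$ and $g_jx\hs$ are nested, and $g_iy\hs$ and $g_jy\hs$ are nested. The element $g=g_i^{-1}g_j$ satisfies $g\hs\subsetneq\hs$. An inclusion $x\hs\subset gx\hs$ would give $x\hs\subset\bigcap_{n\geq0}g^n\hs=\emptyset$. So $gx\hs\subsetneq x\hs$, and in the same way $gy\hs\subsetneq y\hs$. Thus $x\hs$ and $y\hs$ are disjoint members of $U(g)$, which contradicts Lemma \ref{lem:skewer}.
\end{proof}

Branching will come from the next lemma. Its proof is the argument of the ``all or nothing'' lemma of Kar and Sageev \cite{KS19}; see also Jankiewicz \cite{Jan20} in higher dimensions.

\begin{lemma}\label{lem:branch}
Let $b,c\in\Gamma$ and $\hs\in U(b)$. If $c\hs\subset\hs$ and $c\hs\notin U(b)$, then $\hs$ is $(d^2|b|+|c|)$-branching.
\end{lemma}

\begin{proof}
Choose $1\leq k\leq d$ with $b^k\hs\subsetneq\hs$, and put $\ls=c\hs$. The half-spaces $b^{kj}\ls$, for $0\leq j\leq d$, lie in $\hs$ and do not all cross each other. So for some $1\leq j\leq d$, the half-spaces $\ls$ and $b^{kj}\ls$ are nested or disjoint. We cannot have $b^{kj}\ls\subsetneq\ls$, because $\ls\notin U(b)$. We cannot have $\ls\subset b^{kj}\ls$ either, because then $\ls\subset\bigcap_{n\geq0}b^{kjn}\hs=\emptyset$. So they are disjoint, and we take $x=c$ and $y=b^{kj}c$.
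\end{proof}

\section{From half-spaces to product sets}\label{sec:product}

\subsection{A decomposition of skewered half-spaces into strands}

When no branching occurs, the object with few translates is a periodic family of half-spaces. These families are two-sided relatives of Hagen's unidirectional boundary sets \cite{Hag13}. The homomorphism in Lemma \ref{lem:tau} is the transfer character used by Caprace in the appendix to \cite{CFI16}. We prove what we need about them.

Let $a$ be an automorphism of $X$ and put $\hat a=a^{d!}$. By Lemma \ref{lem:skewer}, $\hat a\ks\subsetneq\ks$ for every $\ks\in U(a)$. For $\ks,\ls\in U(a)$, write $\ks\preceq\ls$ if $\hat a^n\ks\subset\ls$ for some $n\in\Z$, or equivalently for all large $n$. This is a preorder, and we call its equivalence classes the \emph{strands} of $a$.

Each strand is a finite union of $\langle\hat a\rangle$-orbits. The positive powers of $a$ have the same strands as $a$. If $\Lambda$ is a strand of $a$, then $\Lambda^*$ is a strand of $a^{-1}$, and $g\Lambda$ is a strand of $gag^{-1}$.

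The \emph{hull} of a strictly decreasing sequence $(\ks_n)_{n\in\Z}$ is the set of half-spaces that contain some $\ks_n$ and are contained in some $\ks_m$.

\begin{lemma}\label{lem:strand}
Let $a$ be an automorphism of $X$.
\begin{enumerate}
\item If $\ks_1,\ldots,\ks_m$ lie in distinct strands of $a$, there are integers $n_i$ such that the half-spaces $\hat a^{n_i}\ks_i$ cross pairwise. In particular, $a$ has at most $d$ strands.
\item The strictly decreasing sequences $(\ks_n)_{n\in\Z}$ in $U(a)$ have at most $d^2$ different hulls. If such a sequence lies in one strand, then its hull is that strand.
\item Let $\Lambda$ be a strand of $a$, and let $g$ be an automorphism with $g\Lambda=\Lambda$. If $\Lambda$ meets $U(g)$, then it is a strand of $g$. If it meets neither $U(g)$ nor $U(g^{-1})$, then all its members have finite $\langle g\rangle$-orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
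(1) Renumber so that $\ks_j\not\preceq\ks_i$ whenever $i<j$. Using (F1), choose $n_1,n_2,\ldots$ in turn, each so large that $\hat a^{n_j}\ks_j$ contains no $\hat a^{n_i}\ks_i$ with $i<j$. The opposite inclusions are excluded by the numbering. So no two of these half-spaces are nested, and they cross by Lemma \ref{lem:skewer}.

(2) Some $\langle\hat a\rangle$-orbit $\{\hat a^j\ls\mid j\in\Z\}$ contains $\ks_n$ for infinitely many $n>0$, and the corresponding exponents $j$ tend to $+\infty$. Let $\Lambda_+$ be the strand of $\ls$. A half-space contains some $\ks_n$ if and only if it contains some $\hat a^j\ls$, that is, if and only if it contains a member of $\Lambda_+$. In the same way there is a strand $\Lambda_-$ meeting the sequence such that a half-space lies in some $\ks_m$ if and only if it lies in a member of $\Lambda_-$. The hull is thus determined by the pair $(\Lambda_+,\Lambda_-)$.

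Suppose that $\Lambda_+=\Lambda_-=\Lambda$. Then the hull contains $\Lambda$. Conversely, a half-space lying between two members of $\Lambda$ satisfies condition (2) of Lemma \ref{lem:skewer}. So it belongs to $U(a)$, and hence to $\Lambda$.

(3) Let $\ks\in\Lambda\cap U(g)$. By (2), the hull of $(\hat g^n\ks)_{n\in\Z}$ is equal both to $\Lambda$ and to the strand of $g$ containing $\ks$. For the last assertion, note that $\Lambda$ has finite width. So an infinite $\langle g\rangle$-orbit in $\Lambda$ contains two distinct nested half-spaces.
\end{proof}

\begin{lemma}\label{lem:tau}
Let $\Lambda$ be a strand. There is a homomorphism $\tau_\Lambda$ from the stabilizer of $\Lambda$ to $\Z$ such that:
\begin{enumerate}
\item $|\tau_\Lambda(g)|\leq\dist(p,gp)$;
\item $\tau_\Lambda(g)>0$ if $\Lambda$ is a strand of $g$;
\item the number of members of $\Lambda$ containing exactly one of $p$ and $gp$ is bounded as $g$ ranges over $\ker\tau_\Lambda$.
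\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ be a strand of $a$. For a vertex $x$ and for $\ks\in\Lambda$, put
\[
D(x)=\{\ls\in\Lambda\mid x\notin\ls\},\qquad D(\ks)=\{\ls\in\Lambda\mid\ls\subset\ks\}.
\]
Each of these sets meets each of the finitely many $\langle\hat a\rangle$-orbits of $\Lambda$ in a set of the form $\{\hat a^n\ls\mid n\geq0\}$. So any two of them have finite symmetric difference. The integer $[D:D']=|D\setminus D'|-|D'\setminus D|$ satisfies $[D:D'']=[D:D']+[D':D'']$.

For $z$ a vertex or a member of $\Lambda$, set $\eta(z)=[D(p):D(z)]$. For $g$ stabilizing $\Lambda$, set $\tau_\Lambda(g)=\eta(gp)$. Since $D(gz)=gD(z)$, we have
\begin{equation}\label{eq:eta}
\eta(gz)=\tau_\Lambda(g)+\eta(z).
\end{equation}
Hence $\tau_\Lambda$ is a homomorphism, and (1) follows from (F1). If $\ls\subsetneq\ks$ in $\Lambda$, then $\eta(\ls)>\eta(\ks)$. Taking $\ls=\hat g\ks$ gives (2).

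In particular $\tau_\Lambda(\hat a)>0$. By \eqref{eq:eta}, $\eta$ is an increasing arithmetic progression along each $\langle\hat a\rangle$-orbit in $\Lambda$. So there is $R$ such that $p\in\ks$ whenever $\eta(\ks)<-R$, and $p\notin\ks$ whenever $\eta(\ks)>R$. If $\tau_\Lambda(g)=0$, the same holds with $gp$ in place of $p$, again by \eqref{eq:eta}. Only finitely many $\ks\in\Lambda$ satisfy $|\eta(\ks)|\leq R$, which proves (3).
\end{proof}

The case $k=0$ of the next lemma goes back to Sageev \cite{Sag95}.

\begin{lemma}\label{lem:flat}
Let $H$ be a finitely generated group acting on $X$ and preserving each of the strands $\Lambda_1,\ldots,\Lambda_k$, where $k\geq0$. Suppose that
\begin{equation}\label{eq:elementary}
U(g)\subset\bigcup_{i=1}^k(\Lambda_i\cup\Lambda_i^*)\qquad\text{for all }g\in H.
\end{equation}
Then the kernel $N$ of $(\tau_{\Lambda_1},\ldots,\tau_{\Lambda_k}):H\to\Z^k$ fixes a point of $X$, and $H$ acts by translations on a flat of $X$.
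\end{lemma}

\begin{proof}
Since $H$ is finitely generated, the half-spaces that separate two points of $Hp$ fall into finitely many $H$-orbits. Consider one such orbit that is not contained in $\bigcup_i(\Lambda_i\cup\Lambda_i^*)$. By \eqref{eq:elementary} it is an antichain. So for each $g\in H$, at most $d$ of its members contain $gp$ but not $p$. With (F1) and Lemma \ref{lem:tau}(3), this shows that $Np$ is bounded.

The CAT(0) metric on $X$ is complete and quasi-isometric to $\dist$. So the fixed set $Y$ of $N$ is nonempty, closed and convex \cite[II.2.8]{BH99}. The free abelian group $H/N$ acts on $Y$, and this action is proper by Lemma \ref{lem:tau}(1). Every automorphism of $X$ is semisimple, meaning that it attains its minimal displacement \cite{Bri99}. The same is then true of its restriction to an invariant closed convex set \cite[II.6.2]{BH99}. By the flat torus theorem \cite[II.7.1]{BH99}, a group $\Z^r$ acting properly by semisimple isometries on a CAT(0) space acts by translations on an $r$-dimensional flat.
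\end{proof}

\subsection{Proof of Theorem \ref{th:general} via successive stabilizers}

In view of Lemma \ref{lem:flat}, it is enough to prove the following.

\begin{proposition}\label{prop:descent}
There are a finitely generated subgroup $H\leq\Gamma$ and $H$-invariant strands $\Lambda_1,\ldots,\Lambda_k$, with $0\leq k\leq d$, such that \eqref{eq:elementary} holds and $S$ is covered by at most $(2d^5)^de^{52d^3h}$ left cosets of $H$.
\end{proposition}

We need two lemmas. The first provides one step of the construction, and the second bounds the number of steps.

\begin{lemma}\label{lem:key}
Let $\ks\in U(g)$ for some $g\in\Gamma$. There are $\hs\in\Gamma\ks$, an element $a\in\Gamma$ with $\hs\in U(a)$, and a set $\cO$ equal either to $\{\hs\}$ or to the strand of $a$ containing $\hs$, such that
\[
\#\{s\cO\mid s\in S\}\leq2d^5e^{26d^2h}.
\]
\end{lemma}

\begin{proof}
Put $w=2d^2e^{6h}$ and $r=6d^2+2$. Every member of $\Gamma\ks$ is skewered by a conjugate of $g$, so we are done if some $\ls\in\Gamma\ks$ has $|S\ls|\leq2d^5e^{26d^2h}$. In particular, it suffices to find $\ls\in\Gamma\ks$ such that
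\begin{equation}\label{eq:goal}
S\ls\text{ has width at most }dw,\quad\text{and }\ls\text{ or }\ls^*\text{ is $r$-branching}.
\end{equation}
Indeed, taking complements preserves chains, so Lemma \ref{lem:chain} and Dilworth's theorem then give
\[
|S\ls|\leq dw\cdot d^2e^{(2r+4)h}=2d^5e^{(12d^2+14)h}\leq2d^5e^{26d^2h}.
\]

By Lemma \ref{lem:antichain}, there is $\hs\in\Gamma\ks$ such that $S\hs$ has width at most $w$. If $S\hs$ is an antichain, then $|S\hs|\leq w$ and we are done. Otherwise there is $a\in S^2$ with $a\hs\subsetneq\hs$. Put $\hs_n=a^n\hs$ for $n\in\Z$, and
\[
P=\{u\in S^2\mid u\hs\subset\hs\}.
\]
For each maximal member of $S\hs$, choose an element of $S$ sending $\hs$ to it. These elements form a set $F$ with $|F|\leq w$ and $S\subset FP$.

Call $n\in\Z$ \emph{good} if $u\hs_n\in U(a)$ for every $u\in P$. If $n$ is good, then $S\hs_n\subset\bigcup_{f\in F}fU(a)$, so $S\hs_n$ has width at most $dw$. At least one of the following four cases occurs.

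\smallskip
\emph{Case 1: $0$ is not good.} Some $u\in P$ satisfies $u\hs\notin U(a)$. By Lemma \ref{lem:branch} with $b=a$ and $c=u$, the half-space $\hs$ is $r$-branching. So \eqref{eq:goal} holds for $\ls=\hs$.

\smallskip
\emph{Case 2: some $n$ is good and $n+1$ is not.} Choose $u\in P$ with $u\hs_{n+1}\notin U(a)$, and put $b=u^{-1}au\in S^6$. Then $\hs_n\in U(b)$, while $a\hs_n\subset\hs_n$ and $a\hs_n\notin U(b)$. By Lemma \ref{lem:branch}, $\hs_n$ is $r$-branching. So \eqref{eq:goal} holds for $\ls=\hs_n$.

\smallskip
\emph{Case 3: some $n$ is good and $n-1$ is not.} Choose $u\in P$ with $u\hs_{n-1}\notin U(a)$, and put $b=u^{-1}a^{-1}u$. Then $\hs_n^*\in U(b)$, while $a^{-1}\hs_n^*\subset\hs_n^*$ and $a^{-1}\hs_n^*\notin U(b)$. So $\hs_n^*$ is $r$-branching, and \eqref{eq:goal} holds for $\ls=\hs_n$.

\smallskip
\emph{Case 4: every integer is good.} Let $\cO$ be the strand of $a$ containing $\hs$. It is the hull of $(\hat a^n\hs)_{n\in\Z}$, which is also the hull of $(\hs_n)_{n\in\Z}$. For $u\in P$, the set $u\cO$ is therefore the hull of $(u\hs_n)_{n\in\Z}$, and this sequence lies in $U(a)$. By Lemma \ref{lem:strand}(2), $u\cO$ takes at most $d^2$ values. Since $S\subset FP$, the set $\cO$ has at most $d^2w=2d^4e^{6h}$ translates under $S$.
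\end{proof}

\begin{lemma}\label{lem:steps}
For $1\leq j\leq m$, let $a_j$ be an automorphism of $X$, let $\hs_j\in U(a_j)$, and let $\cO_j$ be either $\{\hs_j\}$ or the strand of $a_j$ containing $\hs_j$. Suppose that $a_j\cO_i=\cO_i$ and $\hs_j\notin\cO_i\cup\cO_i^*$ whenever $i<j$. Then $m\leq d$.
\end{lemma}

\begin{proof}
We show by induction on $m$ that one can choose a member of each $\cO_j$ so that the chosen half-spaces cross pairwise. The lemma then follows from (F2). There is nothing to prove if $m=0$.

Put $a=a_m$. Let $J$ be the set of indices $i<m$ such that every member of $\cO_i$ has finite $\langle a\rangle$-orbit. If $i<m$ and $i\notin J$, then $\cO_i$ is a strand. By Lemma \ref{lem:strand}(3), one of $\cO_i$ and $\cO_i^*$ is then a strand of $a$, which we call $\Lambda_i$. Let $\Lambda_m$ be the strand of $a$ containing $\hs_m$.

The strands $\Lambda_i$ with $i\notin J$ are distinct. Indeed, for $i<j$, the strand $\Lambda_j$ contains $\hs_j$ or $\hs_j^*$, while $\Lambda_i$ contains neither. By Lemma \ref{lem:strand}(1) they have pairwise crossing representatives. After translating these by a common power of $\hat a$, we may assume that $\Lambda_m$ is represented by $\hs_m$. Taking complements where necessary, we obtain pairwise crossing members of the sets $\cO_i$, $i\notin J$, all in $U(a)\cup U(a)^*$.

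The induction hypothesis gives pairwise crossing members of the sets $\cO_i$, $i\in J$. It remains to see that a half-space $\ls$ with $a^k\ls=\ls$ for some $k\geq1$ crosses every $\ks\in U(a)$. Take vertices $x\in\ls$ and $y\in\ls^*$. By Lemma \ref{lem:skewer}, for large $n$ the vertices $a^{\pm kn}x$ and $a^{\pm kn}y$ lie in the four required intersections.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:descent}]
Put $M=2d^5e^{52d^2h}$. We construct triples $(a_j,\hs_j,\cO_j)$ as in Lemma \ref{lem:steps}, one at a time. When $m\geq0$ of them have been constructed, set
\[
\Gamma_m=\{g\in\Gamma\mid g\cO_j=\cO_j\text{ for all }j\leq m\},\qquad S_m=S^2\cap\Gamma_m,\qquad H_m=\langle S_m\rangle.
\]
We maintain the property that $S$ meets at most $M^m$ left cosets of $\Gamma_m$, which is clear for $m=0$. Choosing an element of $S$ in each of these cosets, we get a set $F_m$ with
\begin{equation}\label{eq:cover}
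S\subset F_mS_m\qquad\text{and}\qquad|F_m|\leq M^m.
\end{equation}

Let $\mathcal E=\bigcup_{j\leq m}(\cO_j\cup\cO_j^*)$, which is $H_m$-invariant. Suppose that some $g\in H_m$ skewers a half-space $\ks\notin\mathcal E$. The set $S_m$ is symmetric, contains $1$, and has entropy at most $h(S^2)=2h$. Apply Lemma \ref{lem:key} to $S_m$ and $\ks$. It gives a triple $(a_{m+1},\hs_{m+1},\cO_{m+1})$ with $a_{m+1}\in H_m$ and $\hs_{m+1}\notin\mathcal E$, such that $\cO_{m+1}$ has at most $M$ translates under $S_m$. The hypotheses of Lemma \ref{lem:steps} still hold. The set $S_m$ meets at most $M$ left cosets of $\Gamma_{m+1}$, so $S$ meets at most $M^{m+1}$ of them by \eqref{eq:cover}.

By Lemma \ref{lem:steps}, the construction stops at some $m\leq d$. Put $H=H_m$. Then $U(g)\subset\mathcal E$ for all $g\in H$. If $\cO_j=\{\hs_j\}$, then $H$ preserves $\hs_j$, so no element of $H$ skewers $\hs_j$ or $\hs_j^*$. Hence \eqref{eq:elementary} holds when the $\Lambda_i$ are those $\cO_j$ that are strands. Finally, $S$ is covered by at most $M^d$ left cosets of $H$ by \eqref{eq:cover}.
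\end{proof}

\subsection{Proof of Theorem \ref{th:main} and Corollary \ref{cor:main}}

Assume now that vertex stabilizers have order at most $q$, and put $Q=2^dq$. A subgroup that fixes a point of $X$ preserves a cube, so it has order at most $Q$. This applies in particular to every finite subgroup.

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Proposition \ref{prop:descent} to $S^{2d+1}$, which has entropy $(2d+1)h$. We get a subgroup $H\leq\Gamma$ and strands $\Lambda_1,\ldots,\Lambda_k$. By Lemma \ref{lem:flat}, $H$ has a normal subgroup $N$ of order at most $Q$ such that $H/N$ embeds in $\Z^d$.

\smallskip
\emph{Step 1: an abelian subgroup.} The centralizer $H'$ of $N$ in $H$ has index at most $Q!$. Commutators of elements of $H'$ lie in $N\cap H'$, which is central in $H'$. So $[x^{|N|},y]=[x,y]^{|N|}=1$ for all $x,y\in H'$. The center $A$ of $H'$ thus contains $N\cap H'$ and all $|N|$-th powers, and has index at most $Q^d$ in $H'$. It is a finitely generated abelian group of torsion-free rank at most $d$. The set $S^{2d+1}$ meets at most
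\[
L=Q!\,Q^d\,(2d^5)^d\,e^{52d^3(2d+1)h}
\]
left cosets of $A$. For $g\in S^d$ we have $g^{-1}Sg\subset S^{2d+1}$, so $S$ meets at most $L$ left cosets of $gAg^{-1}$.

\smallskip
\emph{Step 2: a commensurated subgroup.} We intersect conjugates until the rank stabilizes, as one does with dimension in linear groups. Put $A_j=\bigcap_{g\in S^j}gAg^{-1}$, with $A_0=A$. For some $0\leq j\leq d$, the groups $A_j$ and $A_{j+1}$ have the same rank. For every $s\in S$, the group $A_{j+1}$ then has finite index in both $A_j$ and $sA_js^{-1}$. Hence $A_j$ is commensurable with all its conjugates in $\Gamma$.

Start with $B=A$. While $B$ has larger rank than $A_j$, some $g\in S^j$ is such that $B\cap gAg^{-1}$ has smaller rank than $B$. This is because a finite intersection of finite-index subgroups has finite index. Replace $B$ by $B\cap gAg^{-1}$. We end with an intersection $B$ of at most $d+1$ such conjugates, which contains $A_j$ with finite index. So $B$ is commensurable with all its conjugates, and $S$ meets at most $L^{d+1}$ left cosets of $B$. Since $(2d+1)(d+1)\leq6d^2$, we have
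\[
L^{d+1}\leq Ce^{312d^5h},\qquad\text{where }C=\big(Q!\,Q^d(2d^5)^d\big)^{d+1}.
\]

\smallskip
\emph{Step 3: $B$ is virtually central.} Let $\Sigma$ be the set of all strands of elements of $B$. By \eqref{eq:elementary} and Lemma \ref{lem:strand}(3), each of them is one of the $\Lambda_i$ or $\Lambda_i^*$. So $\Sigma$ is finite, and $B$ preserves each of its members. An element has the same strands as its positive powers, so commensurable subgroups give the same set of strands. Therefore $\Gamma$ permutes $\Sigma$.

The kernel $\Gamma'$ of this permutation action has finite index in $\Gamma$ and contains $B$. Consider the homomorphism
\[
\tau=(\tau_\Lambda)_{\Lambda\in\Sigma}:\Gamma'\to\Z^\Sigma.
\]
If $b\in B$ and $\tau(b)=0$, then $U(b)=\emptyset$ by Lemma \ref{lem:tau}(2). By Lemma \ref{lem:flat} with $k=0$, the element $b$ fixes a point, so it has finite order. Thus $\tau$ is injective on a torsion-free subgroup $B'$ of finite index in $B$.

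Let $\gamma_1,\ldots,\gamma_n$ generate $\Gamma'$. The group $B''=B'\cap\bigcap_i\gamma_i^{-1}B'\gamma_i$ has finite index in $B$. For $b\in B''$, the elements $b$ and $\gamma_ib\gamma_i^{-1}$ lie in $B'$ and have the same image under $\tau$, so they are equal. Hence $B''$ is central in $\Gamma'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) The subgroup given by Theorem \ref{th:main} must be finite, so it has order at most $Q$. Hence
\begin{equation}\label{eq:card}
\alpha|S|\leq e^{h(S)/\beta},
\end{equation}
and $|S^n|\geq e^{nh(S)}\geq(\alpha|S|)^{\beta n}$.

(2) Put $S=A\cup A^{-1}\cup\{1\}$. Ruzsa's triangle inequality gives $|S^3|\leq(3K)^3|A|$, and $|S^n|/|S|\leq(|S^3|/|S|)^{n-2}$ for $n\geq3$; see \cite{Hel15}. So $h(S)\leq3\log(3K)$, and Theorem \ref{th:main} applies.

(3) Let $D$ be the diameter of the manifold and $\tilde x$ a point of its universal cover. Let $S$ be the set of elements of $G$ that move $\tilde x$ by less than $3D$. Then $G$ has a presentation with generating set $S$ and relators of length at most $3$ \cite[I.8.10]{BH99}. The volume entropy is the exponential growth rate of the orbit $G\tilde x$, and elements of $S^n$ move $\tilde x$ by less than $3Dn$. So $h(S)\leq3E$, and \eqref{eq:card} bounds $|S|$ in terms of $d$, $q$ and $E$. This leaves finitely many presentations.
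\end{proof}

\subsection{On the optimality of the product theorem}

The factor $(2d^5)^d$ in Theorem \ref{th:general} cannot be replaced by anything smaller than $2^dd!$. This is seen by taking large balls in the automorphism group of the standard cubulation of $\R^d$. The following examples concern Theorem \ref{th:main} and its corollary.

\begin{example}[The exponent depends on the dimension]
Let $G$ be the product of $d$ free groups $\langle x_i,y_i\rangle$. It acts freely on a product of $d$ trees, and its finite-index subgroups have trivial center. Let $S$ consist of the elements $y_i^{\pm1}$ and of all $x_1^{n_1}\cdots x_d^{n_d}$ with $|n_i|\leq m$.

Give each $x_i$ length $1/(dm)$ and each $y_i$ length $1$, so that every element of $S$ has length at most $1$. The lengths of the $d$ coordinates add up. So $G$ has the same exponential growth rate $t$ for this length as one factor, and $h(S)\leq t$. The formula for the entropy of a wedge of two circles \cite{BM23,BF23} reads
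\[
\tanh\Big(\frac{t}{2dm}\Big)=\frac{2}{1+e^t}.
\]
If $t\geq1$, the left side is at least $1/(4dm)$. So in all cases $e^{h(S)}\leq8dm$, while $|S|\geq(2m+1)^d$. Letting $m\to\infty$ shows that Corollary \ref{cor:main}(1) fails for every $\beta>1/d$, whatever $\alpha$ is.
\end{example}

\begin{example}[The abelian subgroup cannot be taken normal]
For $m\geq2$, let
\[
G=\langle x,y_1,\ldots,y_m\mid[y_j,x^j]=1\text{ for }1\leq j\leq m\rangle.
\]
This is a multiple HNN extension of $\langle x\rangle$, and its Bass--Serre tree $T$ has valence $m(m+1)$. The group acts freely on the square complex $T\times\R$, where $x$ translates $\R$ by $1$ and the $y_j$ act trivially on $\R$. Put $\ell=\operatorname{lcm}(1,\ldots,m)$, and let $S$ consist of the $y_j^{\pm1}$ and the $x^i$ with $|i|\leq\ell$. Counting orbit points in $T\times\R$ gives $e^{h(S)}\leq m(m+1)$.

The action on $T$ is minimal and preserves no end and no line. So an abelian normal subgroup acts trivially on $T$, and lies in $\bigcap_j\langle x^j\rangle=\langle x^\ell\rangle$. The set $S$ meets at least $\ell$ of its cosets, and $\ell$ grows exponentially with $m$.
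\end{example}

\begin{example}[Finite stabilizers are not enough]
The lamplighter group $(\Z/2\Z)\wr\Z$ acts properly on a product of two trees, and its finite-index subgroups have trivial center. Let $S$ consist of the shift, its inverse, and all lamp configurations supported in $\{1,\ldots,m\}$. Then $|S|\geq2^m$, but $|S^n|\leq(2n+1)2^{m+2n}$. So $h(S)\leq\log4$ for every $m$.
\end{example}

Two questions remain. The best value of $1/\beta$ in Corollary \ref{cor:main}(1) lies between $d$ and $312d^5$, and we do not know its order of growth. Also, while part (2) of the corollary applies to all finite sets, part (1) requires symmetry, as Kerr's theorem does. No such assumption is needed in free or hyperbolic groups \cite{Saf11,DS20}. To remove it by our method, one would have to carry out Lemma \ref{lem:key} and the passage to stabilizers with positive words only.

\end{document}
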